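\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\P{\mathbb P}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cH{\mathcal H}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cU{\mathcal U}
\def\Li{\mathrm{Li}}\def\GL{\mathrm{GL}}\def\Gr{\mathrm{Gr}}\def\gr{\mathrm{gr}}
\def\mot{\mathfrak m}\def\half{[\tfrac12]}

\begin{document}

\title[Integrality of polylogarithms]{On the integrality of polylogarithms\\ in higher algebraic $K$-theory\\ and the trilogarithm lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
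We show that, for every number field $F$ and every $n\ge2$, the integral combinations of motivic multiple polylogarithms of weight $n$ with trivial cobracket form a lattice, and that away from an explicit finite set of primes this lattice is $K_{2n-1}(F)$ modulo torsion. In weight three we determine the lattice of classical trilogarithms at every odd prime. For abelian fields this proves, up to a power of two, a conjecture of Gangl, Gunnells and Yasaki.
\end{abstract}

\maketitle

\section*{Introduction}

Zagier's conjecture \cite{Zag} predicts that certain integral combinations of values of the $n$-logarithm at elements of a number field $F$ form a lattice commensurable with the regulator lattice of $K_{2n-1}(F)$. A good deal is known after tensoring with $\Q$. Beilinson and Deligne \cite{BD} and de Jeu \cite{dJ} embedded Zagier's group in $\Q\otimes K_{2n-1}(F)$. Its image spans this space for $n=3$ by Goncharov \cite{Go95} and for $n=4$ by Goncharov and Rudenko \cite{GR}, and Kupers, Rudenko and Sierra \cite{KRS} have shown that multiple polylogarithms span it for all $n$. Lichtenbaum's conjecture, however, concerns the lattice $K_{2n-1}(F)$ itself, so to use polylogarithms there one must compare the two integral structures. For $n=2$ this was done by Suslin \cite{Sus} (see also \cite{BdJGRY}). For $n=3$ the question was recently taken up numerically by Gangl, Gunnells and Yasaki \cite{GGY}. They conjecture that a certain quotient $\kappa_3(F)$ of $\zeta_F^*(-2)$ by the covolume of the trilogarithm lattice is an integer. They also ask whether it is divisible by $|K_4(\cO_F)|$, while noting that the two numbers can differ.

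Here we make the comparison for multiple polylogarithms in all weights, away from an explicit set of primes (Theorem~\ref{main}). In weight three we show that, up to powers of two, the trilogarithm lattice is exactly $w_2(F)^{-1}$ times the lattice of $K_5(F)$ (Theorem~\ref{three}). This explains the difference between $\kappa_3(F)$ and $|K_4(\cO_F)|$ and, for abelian fields, settles the odd part of the conjecture and questions of \cite{GGY} (Corollary~\ref{kappa}). Denominators are bounded by a short argument with Galois representations. For the opposite inclusion we construct a cocycle on $\GL_N(F)$ whose values are integral combinations of multiple polylogarithms, and we prove in Theorem~\ref{chern} that it computes the $n$-th Chern class up to sign.

\section{Statement of the main results}

\subsection{}
We fix a number field $F$, with algebraic closure $F^c\subset\C$ and absolute Galois group $G_F$, and an integer $n\ge2$. We put
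\[ w_j=w_j(F):=|H^0(F,\Q/\Z(j))|,\qquad W_n:=w_1w_2\cdots w_{n-1}. \]
Since $p$ divides $w_{p-1}$, every prime $p\le n$ divides $W_n$.

Let $\cA=\bigoplus\cA_n$ be the Hopf algebra of framed mixed Tate motives over $F$, and let $\cL=\cA_{>0}/\cA_{>0}^2$ be its Lie coalgebra \cite{DG,Go05}. The space $E_n:=\mathrm{Ext}^1(\Q(0),\Q(n))$ is the primitive part of $\cA_n$, and also the kernel of the cobracket on $\cL_n$. The Chern character identifies it with $\Q\otimes K_{2n-1}(F)$, and we write $\cK_n$ for the image of $K_{2n-1}(F)$ in $E_n$. The Chern class $c_n$ is $\pm(n-1)!$ times the Chern character.

We use the following known facts. The first two are due to Soul\'e \cite{Sou}, Dwyer and Friedlander \cite{DF}, and Rost and Voevodsky (see \cite[Ch.~VI]{Wei}). The third is due to Borel and Yang \cite{BY}.
\begin{itemize}
\item[(K1)] For every prime $p$, realisation gives $\Q_p\otimes E_n\cong H^1(F,\Q_p(n))$. If $p$ is odd, then $\Z_p\otimes\cK_n$ corresponds to the image of $H^1(F,\Z_p(n))$, and $\Z_p\otimes K_{2n-2}(\cO_F)\cong H^2(\cO_F[1/p],\Z_p(n))$.
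\item[(K2)] For odd $m$ there are an isomorphism $K_{2n-1}(F;\Z/m)\cong H^1(F,\Z/m(n))$ and a surjection $K_{2n-2}(F;\Z/m)\to H^0(F,\Z/m(n-1))$ that are compatible with multiplication by $K_1(F)$.
\item[(K3)] The image of $H_{2n-1}(\GL_n(F),\Q)$ in $H_{2n-1}(\GL(F),\Q)$ contains the Hurewicz image of $K_{2n-1}(F)$.
\end{itemize}
By (K1) and Kummer theory, $p$-adic realisation is injective on the primitive elements of $\cA$, and hence on $\cA$ and $\cL$. Identities in $\cL_n$ may therefore be checked on framed Galois representations.

\subsection{}
Let $\cH$ be the subring of $\cA$ generated by the motivic iterated integrals $I(a_0;a_1,\dots,a_k;a_{k+1})$ with all $a_i$ in $F$. Goncharov's coproduct formula \cite[Th.~1.2]{Go05} has integer coefficients, so $\cH$ is stable under the coproduct and the antipode. We write $\overline{\cH}_n$ for the image of $\cH_n$ in $\cL_n$ and set
\[ \cM_n:=\overline{\cH}_n\cap E_n. \]

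\begin{thm}\label{main}
Let $m$ be the odd part of $w_{n-1}$.
\begin{itemize}
\item[(i)] The group $\cM_n$ is finitely generated, and $nW_n\cM_n\subseteq\cK_n\half$.
\item[(ii)] One has $(n-1)!\,m^{-1}\cK_n\subseteq\cM_n$.
\end{itemize}
In particular $\cM_n[1/W_n]=\cK_n[1/W_n]$.
\end{thm}

\subsection{}
We write $[x]_n$ for the class in $\cL_n$ of $\Li_n(x)=-I(0;1,0,\dots,0;x)$. Let $\tilde\wedge^2F^\times$ be the quotient of $F^\times\otimes F^\times$ by the subgroup generated by all $x\otimes(-x)$, and define
\[ \beta:\Z[F^\times]\to F^\times\otimes\tilde\wedge^2F^\times,\qquad \{x\}\mapsto x\otimes(x\,\tilde\wedge\,(1-x)). \]
Here and below $1-x$ is read as $1$ if $x=1$. We let $\cB_3$ be the group of those elements of $E_3$ that can be written as $\sum n_i[x_i]_3$ with $n_i\in\Z$ and $\beta(\sum n_i\{x_i\})=0$.

This is the `pruned Bloch group' of \cite{GGY}. Indeed, by Borel's theorem, the conditions imposed there on dilogarithms say exactly that the cobracket $\sum n_i[x_i]_2\otimes x_i$ vanishes.

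\begin{thm}\label{three}
For every number field $F$ one has $\cB_3\half=w_2(F)^{-1}\cK_3\half$.
\end{thm}

Let $r$ be the number of archimedean places of $F$, and let $\sim$ denote equality up to sign and an integral power of $2$. The Beilinson regulator embeds $E_3$ in $\R^r$. Up to such a factor, it is given on $\cB_3$ by the single-valued trilogarithm \cite{BD,dJ}. The invariant of \cite[\S1.4]{GGY} thus satisfies
\[ \kappa_3(F)\sim\frac{\pi^{2r}w_3\,\zeta_F^*(-2)}{3^r\,\mathrm{covol}(\cB_3)}, \]
whereas Lichtenbaum's conjecture at $s=-2$ states that
\begin{equation}\label{licht}
\pi^{2r}w_3\,\zeta_F^*(-2)\sim|K_4(\cO_F)|\,\mathrm{covol}(\cK_3).
\end{equation}
The latter is a theorem if $F$ is abelian over $\Q$ (see \cite{BG,HK}, and \cite[\S2]{BdJGRY} for the normalisation).

\begin{cor}\label{kappa}
The formula \eqref{licht} holds for $F$ if and only if
\[ \kappa_3(F)\sim|K_4(\cO_F)|\cdot(w_2(F)/3)^r. \]
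In particular, if $F$ is abelian over $\Q$, then $\kappa_3(F)$ belongs to $\Z\half$. In that ring it is divisible by $|K_4(\cO_F)|$, and by $\kappa_3(F')$ for every subfield $F'$ of $F$.
\end{cor}

\begin{remark}\hfill

(i) Zagier's group in weight $n$ is the intersection of $E_n$ with the $\Z$-span of the elements $[x]_n$. Theorem~\ref{main}(i) shows that it is finitely generated for every $n$, as his conjecture requires.

(ii) The primes to be inverted must depend on $F$. If $F=\Q(\mu_p)$, then $[1]_n=p^{n-1}\sum_{\zeta^p=1}[\zeta]_n$ lies in $p^{n-1}\cM_n$. For odd $n$ and almost all $p$ the element $[1]_n$ is not in $p(\Z_p\otimes\cK_n)$, and then the power of $p$ in Theorem~\ref{main}(i) is best possible.

(iii) We do not determine $\cB_3$ at the prime $2$. For $n\ge4$ the elements constructed to prove Theorem~\ref{main}(ii) involve multiple polylogarithms, and we do not reduce them to classical ones.
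\end{remark}

\section{Bounds for denominators}

In this section we establish the upper bounds in both theorems.

\begin{prop}\label{upper}
Theorem~\ref{main}(i) is valid, and $w_2\cB_3\subseteq\cK_3\half$.
\end{prop}

\subsection{}
Let $p$ be a prime, and assume that $F$ contains $\sqrt{-1}$ if $p=2$. The image of the $p$-adic cyclotomic character $\chi$ is then procyclic. We choose $\gamma\in G_F$ such that $c:=\chi(\gamma)$ generates it, so that $c^j-1$ and $w_j$ have the same $p$-adic valuation.

The eigenspaces of $\gamma$ split the weight filtration of every mixed Tate representation. Suppose that $\alpha\in\cA_n$ is represented by a motive with framings $v$ in weight $0$ and $f$ in weight $-2n$. Let $\tilde v$ and $\tilde f$ be the eigenvector and the eigenfunctional that lift them. For $g\in\ker\chi$ we set $\alpha(g):=\tilde f(g\tilde v)$. The map $\alpha\mapsto\alpha(g)$ is a ring homomorphism. If $\alpha$ is primitive, then $g\mapsto\alpha(g)$ is the restriction to $\ker\chi$ of its class in $H^1(F,\Q_p(n))$.

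The estimate for eigenvectors in the next proof is of the kind used by Litt \cite{Litt}.

\begin{lemma}\label{denom}\hfill
\begin{itemize}
\item[(i)] If $\alpha\in\cH_n$, then $W_n\alpha(g)\in\Z_p$ for all $g\in\ker\chi$.
\item[(ii)] If $\alpha\in E_n$ and $\alpha(g)\in\Z_p$ for all $g\in\ker\chi$, then $\alpha$ lies in the image of $H^1(F,\Z_p(n))$.
\end{itemize}
\end{lemma}

\begin{proof}
The realisation of $\alpha\in\cH_n$ comes from a Galois lattice $T=T^0\supset\dots\supset T^{n+1}=0$ with integral framings, in which $T^j/T^{j+1}$ is a sum of copies of $\Z_p(j)$. For an iterated integral, $T$ is the completed $\Z_p$-span of a torsor of paths on a punctured line, truncated and filtered by powers of the augmentation ideal. In general one takes tensor products and direct sums.

Choose a splitting $T=\bigoplus T_j$ of $\Z_p$-modules. Write $\gamma=D+N_1+N_2+\cdots$ and $g=1+g_1+g_2+\cdots$, where $D$ acts as $c^j$ on $T_j$, and $N_k$ and $g_k$ raise degrees by $k$. Let $v_j$ be the component of $\tilde v$ of degree $j$, and let $f_i$ be the restriction of $\tilde f$ to $T_{n-i}$. The equations $\gamma\tilde v=\tilde v$ and $\tilde f\gamma=c^n\tilde f$ read
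\begin{equation}\label{rec}
(c^j-1)v_j=-\sum_{k\ge1}N_kv_{j-k},\qquad c^{n-i}(c^i-1)f_i=\sum_{k\ge1}f_{i-k}N_k.
\end{equation}
Hence $d_jv_j$ and $d_if_i$ are integral, where $d_j:=(c-1)\cdots(c^j-1)$. Since $\tilde f(\tilde v)=0$, one has
\begin{equation}\label{coef}
\alpha(g)=\sum_{i+j\le n-1}f_i\,g_{n-i-j}\,v_j.
\end{equation}
Gaussian binomial coefficients are integral polynomials, so $d_id_j$ divides $d_{n-1}$ in each term. This proves (i).

The group $\chi(G_F)$ has $p$-cohomological dimension one. The restriction map $H^1(F,\Z_p(n))\to\mathrm{Hom}_{G_F}(\ker\chi,\Z_p(n))$ is therefore surjective. Its kernel is finite, and (ii) follows.
\end{proof}

\subsection{}
We turn to the proof of Proposition~\ref{upper}. The Dynkin operator on $\cA$, which is the convolution of the antipode with the grading operator, preserves $\cH$, kills $\cA_{>0}^2$ and acts as $n$ on $E_n$. So $n\cM_n$ is contained in $\cH_n\cap E_n$. Lemma~\ref{denom} and (K1), applied at all odd primes, now give $nW_n\cM_n\subseteq\cK_n\half$. The same argument over $F(\sqrt{-1})$ shows that $\cM_n$ is bounded in $\Q_2\otimes E_n$. As $\cK_n$ is finitely generated, so is $\cM_n$.

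Now take $\xi=\sum n_i[x_i]_3$ in $E_3$ with $\beta(\sum n_i\{x_i\})=0$. We claim that the primitive element of $\cA_3$ above $\xi$ is
\[ \alpha:=\sum n_i\bigl(\Li_3(x_i)+\tfrac16\log^2(x_i)\log(1-x_i)\bigr). \]
The reduced coproduct of $\Li_3$ is $\Li_2\otimes\log+\frac12\Li_1\otimes\log^2$. The tensor $\sum n_i(1-x_i)\otimes x_i\otimes x_i$ is symmetric in $\cA_1^{\otimes3}$, so the image of $\alpha$ in $\cA_1^{\otimes3}$ is zero. The $(1,2)$-part of the coproduct of $\alpha$ lies in $\cA_1\otimes\cA_1^2$, and therefore vanishes. The $(2,1)$-part lies in $E_2\otimes\cA_1$ and equals the cobracket of $\xi$, so it vanishes too. This proves the claim.

Let $p$ be odd. Since $3$ divides $w_2$, it is enough by Lemma~\ref{denom}(ii) to show that $w_2\sum n_i\Li_3(x_i)(g)\in\Z_p$. If $p\nmid w_1$, this is Lemma~\ref{denom}(i).

If $p\mid w_1$, then $q:=c-1$ has the same valuation as $w_2$. By \eqref{rec} one has, modulo $q$,
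\[ qv_1\equiv-N_1v,\quad q^2v_2\equiv\tfrac12N_1^2v,\quad qf_1\equiv fN_1,\quad q^2f_2\equiv\tfrac12fN_1^2. \]
Thus \eqref{coef} gives
\[ q^2\Li_3(x)(g)\equiv\tfrac12f(g_1N_1^2-2N_1g_1N_1+N_1^2g_1)v. \]
Here $T$ is formed from the paths on $\P^1\setminus\{0,1,\infty\}$ from the unit tangent vector at $0$ to $x$. Its graded module is a truncated free algebra on two letters $e_0,e_1$. The group $G_F$ acts on the two standard loops by raising them to the power $\chi$ and conjugating by an element of the commutator subgroup. As $p$ is odd, this action contributes nothing in degree one modulo $q$. So, modulo $q$, the degree one part of any $\sigma\in G_F$ is multiplication by $k_x(\sigma)e_0+k_{1-x}(\sigma)e_1$, where $k_y:G_F\to\Z_p/q$ is the Kummer character of $y$. We obtain
\[ q^2\Li_3(x)(g)\equiv\pm\tfrac12k_x(\gamma)\bigl(k_x(\gamma)k_{1-x}(g)-k_x(g)k_{1-x}(\gamma)\bigr), \]
with a sign independent of $x$. The right hand side is the value of a homomorphism on $\beta(\{x\})$. Hence $q\sum n_i\Li_3(x_i)(g)\in\Z_p$, and Proposition~\ref{upper} is proved.

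\section{An integral cocycle}

\subsection{}
We first explain how analytic identities are transferred to $\overline{\cH}_n$. Call an open subset $X$ of an affine space over $F$ \emph{multilinear} if it is defined by the non-vanishing of finitely many polynomials of degree at most one in each variable. The irreducible factors of such a polynomial over $F^c$ involve disjoint sets of variables, so they are defined over $F$. Hence $H^1(X_{F^c},\Q_p(1))=\Q_p\otimes U(X)$, where $U(X):=\cO(X)^\times/F^\times$.

A \emph{symbol} is an element $S$ of $U(X)^{\otimes n}$ whose associated iterated integral of $d\log$-forms is homotopy invariant. Note that its coefficients are integers. A local analytic function \emph{has symbol $S$} if it differs from this integral by a $\C$-linear combination of shorter such integrals. By Chen's theory \cite{Chen}, the function determines $S$. Moreover $S$ defines a functional on $J^n/J^{n+1}$, where $J$ is the augmentation ideal of the fundamental group.

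For $x,y\in X(F)$ let $\Pi_{x,y}$ be the $\Q_p$-linearised torsor of paths from $x$ to $y$, taken modulo $J^{n+1}$. It is a mixed Tate representation of $G_F$, framed by $1$ and $S$. We write $I_S(x,y)$ for its class modulo products. This class is additive in $S$, is compatible with morphisms of multilinear varieties, and vanishes on shuffle products.

\begin{lemma}\label{symb}\hfill
\begin{itemize}
\item[(i)] Let $(\mathbb V,v,f)$ be a framed lisse mixed Tate sheaf on $X$ for which the functional $\lambda\mapsto f(\lambda v)$ on $J^n/J^{n+1}$ is $S$. Then $[\mathbb V_y]-[\mathbb V_x]=I_S(x,y)$ modulo products. In particular $I_S(x,z)=I_S(x,y)+I_S(y,z)$.
\item[(ii)] $I_S(x,y)$ is the realisation of an element of $\overline{\cH}_n$.
\item[(iii)] If $n=3$, this element is an integral combination of elements $[u]_3$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), pull back the framing along the transport map $\Pi_{x,y}\otimes\mathbb V_x\to\mathbb V_y$. The two extreme bidegrees contribute $[\mathbb V_x]$ and $I_S(x,y)$, and the others contribute products. The last assertion is the case $\mathbb V_z=\Pi_{x,z}$.

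Any point of $X(F)$ can be joined to a sufficiently general one by changing one coordinate at a time. So for (ii) and (iii) we may replace $X$ by a coordinate line. By multilinearity this is the complement of finitely many $F$-rational points $a$ of the $t$-line. Then $S$ is an integral combination of words in the letters $e_a:=t-a$, and (ii) follows.

For (iii), put $e_\infty:=0$ and let $R$ be the group of symbols for which the assertion holds. If a M\"obius map $\phi$ sends three of the punctures $a,b,c$ to $0,\infty,1$, then $\Li_3(\phi)$ has symbol $-(e_c-e_b)(e_a-e_b)(e_a-e_b)$. By (i) this lies in $R$. Taking $b=\infty$ gives $e_ce_ae_a\in R$. The symbols $6e_ae_ae_a$, $e_ae_ce_a+2e_ce_ae_a$ and $e_ce_ae_a+e_ae_ce_a+e_ae_ae_c$ are shuffle products, and $\cL_3$ is torsion-free. So $R$ contains all words in at most two letters. Taking $b$ finite now gives $e_ce_ae_b+e_ce_be_a\in R$. Subtracting this from the shuffle product of $e_a$ and $e_ce_b$ leaves $e_ae_ce_b$.
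\end{proof}

If a function $H$ has symbol $S$, we fix a rational base point $x_0$ and write $H^\mot$ for the map $I_S(x_0,-):X(F)\to\overline{\cH}_n$. Consider a linear identity between pull-backs of such functions to a multilinear variety. If it holds on a non-empty open set of real points, then it holds for the symbols. It therefore holds for the maps $H^\mot$ up to an additive constant.

\subsection{}
For linear forms $f_0,\dots,f_k$ we put $\omega(f_0,\dots,f_k):=\bigwedge_{i=1}^kd\log(f_i/f_0)$. A hat on a subscript indicates that the corresponding entry of a tuple is omitted. One has the formal identity
\begin{equation}\label{omega}
\textstyle\sum_i(-1)^i\omega(f_{\hat\imath})=0.
\end{equation}
Let $M=(M_{ij})_{0\le i,j<n}$ have positive entries, set $f_i:=\sum_jM_{ij}t_j$, and let $\Delta$ be the simplex $t_j\ge0$ in $\P^{n-1}(\R)$. We define
\[ P(M):=\int_\Delta\omega(f),\qquad G(M):=\int_\Delta\log(f_0/t_0)\,\omega(f). \]
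The first is Aomoto's polylogarithm \cite{Aom,BGSV}. The second is a Grassmannian logarithm in the spirit of Hanamura and MacPherson \cite{HM}. Other versions are studied in \cite{HY,Go13,CGR}. We use this one because it needs no antisymmetrisation, and so introduces no denominators.

\begin{lemma}\label{Gsym}
The function $G$ has a symbol on the multilinear variety $X_n$ of $n\times n$ matrices whose minors are all non-zero. This symbol is invariant under transposition.
\end{lemma}

\begin{proof}
Let $M^{ij}$ be obtained from $M$ by deleting row $i$ and column $j$. Put $C_{ij}:=\det M^{ij}$ and $R_{ij}:=C_{ij}C_{00}/C_{i0}C_{0j}$. For $n=1$ one has $P=1$ and $G=\log M$. Both assertions thus follow by induction from the formulas
\begin{align*}
dP(M)&=\sum_{i,j\ge1}(-1)^{i+j}P(M^{ij})\,d\log R_{ij},\\
dG(M)&=\sum_{i,j\ge1}(-1)^{i+j}G(M^{ij})\,d\log R_{ij}+P(M)\,d\log\frac{\det M}{C_{00}}.
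\end{align*}
To prove these, take as coordinates the $R_{ij}$ with $i,j\ge1$ and the entries in row and column $0$ of $M^{-1}$. Varying the latter with the $R_{ij}$ fixed amounts to rescaling rows and columns of $M$. This does not change $P$. Multiplying row $0$ or column $0$ by $\lambda$ adds $P\log\lambda$ to $G$, and the other rescalings have no effect. This accounts for the last term.

Next regard the $x_k:=f_k/f_0$ as fixed coordinates, and vary only $u:=(M^{-1})_{ji}$ with $i,j\ge1$. The integrands do not change, and only the face $t_j=0$ moves. On this face $\log x_i$ changes by $-d\log u=-d\log R_{ij}$ when the other $x_k$ are fixed. The face has sign $(-1)^j$ in $\partial\Delta$, and the contraction of $\omega(f)$ with $\partial/\partial\log x_i$ is $(-1)^{i-1}\omega(f_{\hat\imath})$. This gives the remaining terms.
\end{proof}

Let $l_0,\dots,l_{2n-1}$ be vectors in general position in an $n$-dimensional space. We define $M$ by $l_{n+i}=\sum_jM_{ij}l_{n-1-j}$ and set $\Gr(l_0,\dots,l_{2n-1}):=G^\mot(M)$.

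\begin{prop}\label{rels}
As functions of vectors $l_0,\dots,l_{2n}$ in general position, the following sums are constant:
\begin{itemize}
\item[(i)] $\sum_k(-1)^k\Gr(l_{\hat k})$, for vectors in $F^n$;
\item[(ii)] $\sum_k(-1)^k\Gr(l_{\hat k}\bmod l_k)$, for vectors in $F^{n+1}$.
\end{itemize}
\end{prop}

\begin{proof}
For (i), view the $l_k$ as real affine functions on $\R^{n-1}$. Write $t_j:=l_{n-j}$ and $f_j:=l_{n+j}$ for $0\le j\le n$, so that $t_0=f_0$. Let $\Delta_j$ be the bounded simplex cut out by the hyperplanes $t_{\hat\jmath}$, with its vertices ordered as the opposite faces. Then $\sum_j(-1)^j\Delta_j=0$, because by induction on the dimension this chain has no boundary.

We work on the non-empty open set where $f_1,\dots,f_n$ are positive on every $\Delta_j$ and $f_0$ is positive on $\Delta_0$. Changing the signs of rows or columns does not affect symbols. Up to the sign $(-1)^n$, the sum in (i) thus corresponds to
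\begin{multline*}
\sum_{j\ge1}(-1)^j\int_{\Delta_j}\log|f_1/t_0|\,\omega(f_{\hat0})+\int_{\Delta_0}\log|f_1/t_1|\,\omega(f_{\hat0})\\
+\sum_{i\ge1}(-1)^i\int_{\Delta_0}\log|f_0/t_1|\,\omega(f_{\hat\imath}).
\end{multline*}
By the relation between the $\Delta_j$ and by \eqref{omega}, this is the integral over $\Delta_0$ of $\omega(f_{\hat0})$ times $-\log|f_1/t_0|+\log|f_1/t_1|-\log|f_0/t_1|=0$.

For (ii), recall that the dual of a configuration of vectors consists of the coordinate functions on its space of linear relations. Duality turns reduction modulo $l_k$ into omission of the $k$-th vector. If $2n$ vectors have matrix $M$, then their dual, in reversed order, has matrix $-M^{\mathrm t}$. So (ii) follows from (i) and Lemma~\ref{Gsym}.
\end{proof}

\subsection{}
We pass to $\GL_N$, for $N\ge n$, by Goncharov's method of flags \cite{Go93}. Let $b_0,\dots,b_k$ be ordered bases of $F^N$, with $b_i=(b_i^0,\dots,b_i^{N-1})$. For $c\in\Z_{\ge0}^{k+1}$ consider the first $c_i$ vectors of each $b_i$. Write $U_c$ for their span and, if $|c|=N$, write $D_c$ for their determinant. We call the tuple \emph{generic} if no $D_c$ vanishes.

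Generic tuples form a resolution of $\Z$, since finitely many of them can always be coned off. Writing $C_*$ for its complex of coinvariants, we obtain a map $H_*(\GL_N(F),\Z)\to H_*(C_*)$. We define $\theta_N:C_{2n-1}\to\overline{\cH}_n$ by
\[ \theta_N(b_0,\dots,b_{2n-1}):=\sum_{|c|=N-n}\Gr(b_0^{c_0},\dots,b_{2n-1}^{c_{2n-1}}\bmod U_c). \]

The \emph{degree} of a chain is the sum of its coefficients. The boundary map $C_{2n}\to C_{2n-1}$ preserves degrees. So every class in $H_{2n-1}(C_*)$ contains a cycle of degree zero, and two such cycles differ by the boundary of a chain of degree zero. We only use cycles of degree zero, which lets us ignore additive constants.

\begin{prop}\label{stable}
The coboundary of $\theta_N$ is constant. The induced homomorphisms on $H_{2n-1}(\GL_N(F),\Z)$ are compatible as $N$ varies, and so define
\[ \Theta:H_{2n-1}(\GL(F),\Z)\to\overline{\cH}_n. \]
\end{prop}

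\begin{proof}
Given $b_0,\dots,b_{2n}$ and $|c|=N-n$, set $x_{c,j}:=\Gr((b_i^{c_i})_{i\ne j}\bmod U_c)$. Let $\epsilon_j$ be the $j$-th unit vector. By Proposition~\ref{rels}, each inner sum in
\[ \sum_{|c|=N-n}\sum_j(-1)^jx_{c,j}-\sum_{|c'|=N-n-1}\sum_j(-1)^jx_{c'+\epsilon_j,j} \]
is constant. After cancellation only the terms with $c_j=0$ remain, and these form the coboundary of $\theta_N$.

Now suppose that $N>n$. Restrict both outer sums to $c_0=c'_0=0$, and let $b_0^0$ be the standard vector $e$ fixed by $\GL_{N-1}(F)$. The terms with $j=0$ give $\theta_N(b_1,\dots,b_{2n})-\theta_{N-1}(\bar b_1,\dots,\bar b_{2n})$, where $\bar b_i$ is the induced basis of $F^N/Fe$. The other terms form the coboundary of a $\GL_{N-1}(F)$-invariant cochain. This proves the compatibility.
\end{proof}

\section{On $\Theta$ and the Chern class}

\subsection{}
The following result fixes the normalisation of our cocycle.

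\begin{thm}\label{chern}
The composite of $\Theta$ with the Hurewicz map $h$ on $K_{2n-1}(F)$ is $\pm c_n$.
\end{thm}

\begin{proof}
By (K3) and Proposition~\ref{stable}, it suffices to show that $\Theta(z)$ has $p$-adic realisation $\pm c_n(z)$ for $z\in H_{2n-1}(\GL_n(F),\Z)$. We represent this class by a cycle $z=\sum n_\rho\rho$ on a finite ordered simplicial complex $Q$ of dimension $2n-1$, carrying a local system $V$ of $n$-dimensional $F$-spaces. Adding disjoint boundaries of $2n$-simplices, we may assume that $z$ has degree zero. Replacing $V$ by its dual changes $c_n$ at most by a sign. We may therefore evaluate $\theta_n=\Gr$ on covectors.

At each vertex $i$ we choose, in this order, a general covector $l_i$, a general vector $v_i$ and a general covector $f_i$. Let $x$ and $y$ be two of these families. An invariant function $\phi(x_0,\dots,x_a;y_0,\dots,y_b)$ defines a cochain on $Q$, with value $\phi(x_0,\dots,x_a;y_a,\dots,y_{a+b})$ on the simplex $(0,\dots,a+b)$. Its coboundary is $d_x\phi+(-1)^ad_y\phi$, where $d_x$ and $d_y$ denote alternating sums over omitted arguments. Hence
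\begin{equation}\label{zig}
\langle d_x\phi,z\rangle=\pm\langle d_y\phi,z\rangle\qquad\text{if }a+b=2n-2.
\end{equation}

Let $\Gr_a$ denote $\Gr$ regarded as a function of $(l_0,\dots,l_a;f_0,\dots,f_{2n-2-a})$. Proposition~\ref{rels}(i) says that, up to constants, $d_f\Gr_0=\Gr(f)$ and $d_f\Gr_a=\pm d_l\Gr_{a-1}$. Repeated use of \eqref{zig} thus gives
\begin{equation}\label{step1}
\Theta(z)=\pm\langle d_f\Gr_{n-1},z\rangle.
\end{equation}

Suppose that all $f_i(v_j)$ are positive, and write $[v_0,\dots,v_k]$ for the affine simplex with the given vertices. By \eqref{omega} we have
\[ \Psi(v;f):=\sum_{i=0}^n(-1)^iG\bigl((f_k(v_j))_{k\ne i}\bigr)=\int_{[v_0,\dots,v_{n-1}]}\log(f_1/f_0)\,\omega(f_1,\dots,f_n). \]
Up to a constant, $d_f\Gr_{n-1}(l;f)$ is $\Psi^\mot(l^*;f)$, where $l^*$ is the basis dual to $(l_{n-1},\dots,l_0)$. We claim that $l^*$ may be replaced by $v$ in \eqref{step1}.

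The integral is alternating in $v$, so after adding a constant in $\cL_n$ we may assume that $\Psi^\mot$ is too. We define it to be zero if the $v_j$ are dependent. The constant $d_f\Psi^\mot$ is alternating in $v$, and hence zero.

We also have $\sum_j(-1)^j\Psi^\mot(v_{\hat\jmath};f)=0$ for any non-zero vectors $v_0,\dots,v_n$ and general $f$. To see this we may assume that the $v_j$ span $V$. Their linear relation then has a support with at least two elements, and the configurations $(v,f)$ with given support form a multilinear variety. Where all $f_i(v_j)$ are positive, the identity holds for the integrals, because the integrand is a form of top degree on $\P(V)$ and we are integrating it over a boundary. So the sum is constant. It changes sign when two indices in the support are interchanged, and is therefore zero.

These relations, together with the vanishing of dependent tuples, define the Steinberg module $\mathrm{St}(V)$ \cite{LS}. This module is the only reduced homology group of the Tits building, and lies in degree $n-2$. Sending the barycentre of $\sigma$ to the span of the $v_i$, or to the intersection of the $\ker l_i$, for $i\in\sigma$, gives two sections of the bundle of buildings over the $(n-2)$-skeleton of $Q$. Their obstruction cocycles are cohomologous. Up to sign these are the $\mathrm{St}(V)$-valued cocycles defined by $v$ and by $l^*$. This cohomology involves only finitely many tuples and relations, and we take $f$ general for all of them. Since $d_f\Psi^\mot=0$, the claim follows, and so
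\begin{equation}\label{step2}
\Theta(z)=\pm\langle\Psi^\mot(v;f),z\rangle.
\end{equation}

Finally let $\ell$ be the covector equal to $1$ on $v_0,\dots,v_{n-1}$, and put
\[ \tilde G(v;f):=\Psi(v;\ell,f_0,\dots,f_{n-1})=\int_{[v_0,\dots,v_{n-1}]}\log(f_0)\,\omega(f_0,\dots,f_{n-1}). \]
Then $d_f\tilde G=\Psi$ by \eqref{omega}. By Stokes' theorem, $d_v\tilde G$ is
\[ A(v;f):=\int_{[v_0,\dots,v_n]}d\log f_0\wedge\dots\wedge d\log f_{n-1}. \]
From \eqref{zig} and \eqref{step2} we get $\Theta(z)=\pm\langle A^\mot,z\rangle$. The theorem now follows from Lemma~\ref{euler} below.
\end{proof}

\subsection{}
We keep the notation of the preceding proof.

\begin{lemma}\label{euler}
The $p$-adic realisation of $\langle A^\mot,z\rangle$ is $\pm c_n(z)$.
\end{lemma}

\begin{proof}
Cohomology is taken over $F^c$ with coefficients in $\Q_p$. We use diagrams $Y=(Y_\sigma)$ of varieties indexed by the simplices of $Q$, with maps from $Y_\sigma$ to $Y_{\sigma'}$ for the faces $\sigma'$ of $\sigma$. The cohomology of $Y$ is that of the associated semi-simplicial variety. It is computed by a spectral sequence with $E_1^{ab}=\bigoplus_{\dim\sigma=a}H^b(Y_\sigma)$.

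Let $V_\sigma$ be the space of sections of $V$ over $\sigma$, and put $Y_\sigma:=V_\sigma\setminus\{0\}$. The Gysin sequence reads
\[ 0\to H^{2n-1}(Q)\to H^{2n-1}(Y)\to H^0(Q)(-n)\to0. \]
The top Chern class is the Euler class. So the middle term, framed by $1\in H^0(Q)$ and by $z$, has class $\pm c_n(z)$.

Next put $Y'_\sigma:=V_\sigma\setminus\bigcup_{i\in\sigma}\ker f_i$. The group $H^b(Y'_\sigma)$ is pure of weight $2b$, so $\gr^W_{2n}H^{2n-1}(Y')=E_2^{n-1,n}$. The cochain
\[ \Omega:\sigma\mapsto\textstyle\bigwedge_{i\in\sigma}d\log f_i\qquad(\dim\sigma=n-1) \]
is a cocycle, since its coboundary consists of $n$-forms pulled back from $\P^{n-1}$. We claim that the framing $1$ maps to $\pm\Omega$.

To check this, extend each $f_i$ to a basis of covectors. Replace each vertex of $Q$ by $n$ vertices, one for each element of this basis, and take as simplices the subsets that project onto simplices of $Q$. The complements of the kernels of a basis cover $V\setminus\{0\}$. The enlarged diagram $Y'$ therefore has the same cohomology as $Y$. The claim can thus be tested over a single vertex of $Q$. There it is the \v Cech description of the generator of $H^{2n-1}(\mathbb A^n\setminus\{0\})$.

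Write $\tau\le\sigma$ if $\tau\cup\sigma$ is a simplex and $\max\tau\le\min\sigma$. Let $\bar Z_\sigma$ be the union of the algebraic simplices $\Delta^\tau$ with $\tau\le\sigma$. It maps to $V_\sigma$, affinely on each $\Delta^\tau$, by sending the vertex $j$ to $v_j$. Let $Z_\sigma$ be the preimage of $Y'_\sigma$. Let $Z'_\sigma\subset Z_\sigma$ be the part where $\dim\tau+\dim\sigma<2n-1$. Each $Z_\sigma$ maps into $Z'_{\sigma'}$ for every proper face $\sigma'$, and so
\begin{equation}\label{split}
H^{2n-1}(Z,Z')=\bigoplus_{\substack{\tau\le\sigma\\ \dim\tau+\dim\sigma=2n-1}}H^{\dim\tau}(Z_\sigma\cap\Delta^\tau,Z_\sigma\cap\partial\Delta^\tau).
\end{equation}
The varieties $Z'_\sigma$ are affine, so $H^{2n-1}(Z')=0$ and \eqref{split} surjects onto $H^{2n-1}(Z)$. We now follow the framings through the maps of mixed Tate representations
\[ H^{2n-1}(Z,Z')\longrightarrow H^{2n-1}(Z)\longleftarrow H^{2n-1}(Y). \]

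In weight zero we may replace $Z$ by $\bar Z$. Each $\bar Z_\sigma$ is a cone, so $W_0H^{2n-1}(Z)=H^{2n-1}(Q)$. The cells $\tau\times\sigma$ subdivide $Q$ by the midpoint map. So $z$ induces, on the summand of \eqref{split} indexed by $(\tau,\sigma)$, the fundamental class of $\tau$ multiplied by $\pm n_{\tau\cup\sigma}$. The sign depends only on the dimensions.

In weight $2n$, the simplices $\sigma$ of dimension at least $n$ contribute nothing, as $\dim Z_\sigma<n$ for them. The image of $1$ is therefore determined by the pull-back of $\pm\Omega$ to $E_1^{n-1,n}$. It lifts to the sum of the forms $\pm\Omega(\sigma)$ in the summands of \eqref{split} with $\dim\tau=n$.

It follows that $\pm c_n(z)=\sum n_\rho[\mathbb V_\rho]$. Here $\mathbb V_\rho$ is the summand with $\tau\cup\sigma=\rho$ and $\dim\tau=n$, framed by $\Omega(\sigma)$ and $\tau$. It depends only on the matrix $(f_i(v_j))_{i\in\sigma,j\in\tau}$. Consider the multilinear variety of those matrices whose minors are all non-zero after a row of ones is added. On it the hyperplanes involved, including the one at infinity, cross normally, so the $\mathbb V_\rho$ are fibres of a lisse sheaf. The period of this sheaf is $A$. Its $n$-fold iterated monodromy is therefore, up to sign and shuffle products, the symbol of $A$. Since $z$ has degree zero, Lemma~\ref{symb}(i) completes the proof.
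\end{proof}

\section{Proofs of the main results}

\subsection{}\label{divide}
In view of Proposition~\ref{upper}, to prove Theorem~\ref{main} we need only consider (ii). Let $\eta\in K_{2n-1}(F)$. The Galois module $\Z/m(n-1)$ is trivial. So (K2) and Kummer theory show that $\eta$ reduces modulo $m$ to a product $x\cdot a$, with $x\in K_{2n-2}(F;\Z/m)$ and $a\in F^\times$.

Let $N$ be a large multiple of $m$, and define $\mu,\pi:\GL_N(F)\times F^\times\to\GL_N(F)$ by $\mu(g,t)=tg$ and $\pi(g,t)=g$. By the definition of the product in $K$-theory \cite{Lod}, the map induced by $\mu$ is the sum, in the $H$-space $B\GL(F)^+$, of the product map, the first projection and $N$ times the second projection. Writing $*$ for the Pontryagin product, we get in $H_{2n-1}(\GL_N(F),\Z/m)$
\[ \mu_*(h(x)\times h(a))=h(x\cdot a)+N\,h(x)*h(a)=h(\eta),\qquad\pi_*(h(x)\times h(a))=0. \]

Let $C'_*$ be the analogue of $C_*$ for $\GL_N(F)\times F^\times$, formed from tuples of pairs $(b_i,t_i)$. The maps $\mu,\pi:C'_*\to C_*$ send such a tuple to $(t_ib_i)$ and to $(b_i)$. By the above, there are a cycle $z$ of degree zero representing $h(\eta)$, a chain $y$ in $C_*$, and chains $u,u'$ in $C'_*$ such that
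\begin{equation}\label{chains}
z=\mu u-\pi u+my,\qquad\partial u=mu'.
\end{equation}
It follows that $y$ has degree zero, that $u'$ is a cycle, and that $\partial y=\pi u'-\mu u'$.

If one basis is multiplied by a variable $t$, then the symbol of $\theta_N$ pulls back to a multiple of $t^{\otimes n}$. Since $n!\,t^{\otimes n}$ is a shuffle product, we have $\theta_N\circ\mu=\theta_N\circ\pi$. Theorem~\ref{chern} and \eqref{chains} now give
\begin{equation}\label{quot}
\pm c_n(\eta)=\theta_N(z)=m\,\theta_N(y)\in m\overline{\cH}_n.
\end{equation}
This proves Theorem~\ref{main}.

\subsection{}
We next prove Theorem~\ref{three}, so we take $n=3$. One inclusion is in Proposition~\ref{upper}. By Lemma~\ref{symb}(iii) and \eqref{quot}, the element $c_3(\eta)/m$ is an integral combination of trilogarithms. It remains to find such a combination that is killed by $\beta$ once $2$ is inverted. In this subsection all groups are tensored with $\Z\half$, and we regard the target of $\beta$ as a direct summand of the tensor cube.

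The $p$-adic arguments of \S3 apply over any finitely generated field of characteristic zero. We apply the proof of Lemma~\ref{symb}(iii) to the generic point of $X_3$, with a base point in $X_3(\Q)$. This gives $\widehat G=\sum n_i\{\phi_i\}$, with $\phi_i\in\Q(X_3)^\times$, such that $G^\mot=\sum n_i[\phi_i]_3$ at the generic point and on a dense open subset. Up to sign, $\beta(\widehat G)$ is the iterated cobracket of $G^\mot$. Since $G^\mot$ comes from a lisse sheaf on all of $X_3$, the tensor $\beta(\widehat G)$ involves only units on $X_3$.

Let $\widehat\theta$ be obtained from $\theta_N$ on replacing $G^\mot$ by $\widehat G$. We may assume that $\widehat\theta(y)\in\Z[F^\times]$ is defined. Indeed, the complexes of tuples remain resolutions if we keep only those tuples whose subtuples, when completed on the left by general entries, satisfy a given invariant dense open condition. We shall show that $\beta(\widehat\theta(y))=0$.

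Let $\cU_k$ be the group of functions on $(k+1)$-tuples of bases generated by $\Q^\times$ and the ratios $D_c/D_{c'}$. Let $\cU'_k$ be generated by $\cU_k$ and the ratios $t_i/t_j$. Then $B:=\beta(\widehat\theta)$ lies in $\cU_5^{\otimes3}$. These groups are free over $\Z\half$. Taking iterated cobrackets at generic points in Proposition~\ref{stable} and \S\ref{divide} therefore shows that $dB$ is constant and that $\mu^*B=\pi^*B$.

Let $\Lambda_k$ be the free module on $\{0,\dots,k\}$. The cosimplicial module $\Lambda_\bullet$ is contractible, and hence so is $\mathrm{Sym}^N\Lambda_\bullet$. One has
\[ \cU_\bullet=\Q^\times\oplus\ker(\mathrm{Sym}^N\Lambda_\bullet\to\Z\half),\qquad\cU'_\bullet=\cU_\bullet\oplus\ker(\Lambda_\bullet\to\Z\half). \]
So the cohomology of $\cU_\bullet$ and of $\cU'_\bullet$ is free and lies in degrees $0$ and $1$. By the Eilenberg--Zilber and K\"unneth theorems, their tensor cubes have no cohomology in degrees above $3$.

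Vanishing in degree $5$ shows that $B$ is the sum of a constant and a coboundary $d\psi$, with $\psi\in\cU_4^{\otimes3}$. Then $\pi^*\psi-\mu^*\psi$ is a cocycle of degree $4$, and so it is also a coboundary. Since $y$ has degree zero and $u'$ is a cycle, we conclude that
\[ \beta(\widehat\theta(y))=\psi(\partial y)=(\pi^*\psi-\mu^*\psi)(u')=0. \]
Thus $m^{-1}\cK_3\subseteq\cB_3\half$, and Theorem~\ref{three} follows.

\subsection{}
Lastly we deduce Corollary~\ref{kappa}. Theorem~\ref{three} gives $\mathrm{covol}(\cK_3)\sim w_2^r\,\mathrm{covol}(\cB_3)$, and hence the stated equivalence. The number $w_2(F')/3$ is an integer dividing $w_2(F)/3$, and $F'$ has at most $r$ archimedean places. So it only remains to see that, for odd $p$, the $p$-part of $|K_4(\cO_{F'})|$ divides $|K_4(\cO_F)|$.

The functor $H^2$ is right exact on constructible $p$-torsion sheaves on $\mathrm{Spec}\,\cO_{F'}[1/p]$, and it vanishes on sheaves with finite support. The trace map for $F/F'$ on $\Z/p^k(3)$ has cokernel with finite support. It therefore induces a surjection on $H^2$, and the required divisibility follows from (K1).

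\end{document}
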